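\documentclass[onecolumn]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{amsthm}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\allowdisplaybreaks

\begin{document}
\title{The Capacity-Distortion Function and the Capacity of Memoryless Relay Channels Are Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bistatic integrated sensing and communications over a discrete memoryless relay channel is studied. Liu, Li, Ong, and Yener bounded the capacity-distortion function of this model from above and below, and left its characterization for general channels open. It is shown here that no computable characterization exists. Given a channel with rational transition probabilities and alphabets of size at most $N$, no algorithm can approximate the capacity-distortion function to within $o(\log N)$ bits, whereas an error of $\log N$ bits is trivial. The same is proved for the ordinary capacity of the relay channel. Hence no single-letter or finite-letter formula with computable cardinality bounds gives either quantity, even up to a constant gap. The proof constructs relay channels whose near-optimal codes must encode finite permutation actions, and then applies the undecidability of subgroup tests established by Bowen, Chapman, Lubotzky, and Vidick. An elementary example is also given in which the hybrid-partial-decode-and-compress-forward scheme attains asymptotically at most half of the capacity.
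\end{abstract}

\section{Introduction}
In bistatic integrated sensing and communications (ISAC), a receiver uses one signal both to decode a message and to estimate parameters of the environment. The best rate compatible with an estimation error $D$ is the capacity-distortion function $C(D)$. It has a single-letter expression for point-to-point channels~\cite{zhang} and for two-hop line channels~\cite{salimi}.

Liu, Li, Ong, and Yener~\cite{liu} formulated the problem for a general state-dependent relay channel. They proved an upper bound of cut-set type, and a lower bound based on a hybrid of partial decode-forward and compress-forward~\cite{ceg,cmg}. Their bounds determine the minimum distortion of every channel, and they determine $C(D)$ for three classes of channels. The general case was left open.

That case contains the relay capacity problem, which goes back to van der Meulen~\cite{vdm} and to Cover and El~Gamal~\cite{ceg}. The cut-set bound is known to be loose~\cite{aleksic,wu}, and El~Gamal, Gohari, and Nair~\cite{egn} strengthened it for general channels. A capacity formula was recently proposed by Ponniah~\cite{ponniah} and refuted by Shiu~\cite{shiu}. Behind these efforts lies a question of the kind raised by K\"orner~\cite{korner}: does the capacity have a computable characterization at all?

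Negative answers are known for other models. Capacity is uncomputable for channels with memory~\cite{elkouss}. Li~\cite{li1} proved that the solvability of network coding problems is undecidable, and related results hold for entropic and almost entropic polymatroids~\cite{ky,yashfe}. The network coding and polymatroid results concern exact feasibility and involve an unbounded number of nodes or variables. To our knowledge, it was not known whether approximating the Shannon capacity can be undecidable for a memoryless network with a fixed number of nodes.

\subsection{Contributions}
We settle the general characterization problem of~\cite{liu} in the negative, with or without sensing.
\begin{itemize}
\item We prove that neither $C(D)$ nor the capacity of the three-node relay channel can be approximated algorithmically to within $o(\log N)$ bits, where $N$ is the largest alphabet size. This order is optimal. No effective sequence of converse bounds can approach either quantity to this accuracy on all channels. In particular, the gap between the bounds in~\cite{liu} cannot be closed by any finite-letter formula.
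\item We show that the sensing constraint is a source of uncomputability in its own right. The result for $C(D)$ holds on channels whose unconstrained capacity is known up to a negligible error.
\item We give an explicit channel on which the lower bound of~\cite{liu}, optimized over all auxiliary random variables, loses asymptotically at least half of $C(D)$.
\end{itemize}
Apart from textbook information theory, the proof uses one external result: the undecidability of approximating the value of a subgroup test. This is due to Bowen, Chapman, Lubotzky, and Vidick~\cite{bclv} and Bowen, Chapman, and Vidick~\cite{bcv}, who build on $\mathsf{MIP}^*=\mathsf{RE}$~\cite{mipre}. One step of our converse adapts H{\aa}stad's Fourier analysis~\cite{hastad} of a noisy version of the linearity test of~\cite{blr}. The channel construction and its converse are the new ingredients.

\subsection{Organization and Notation}
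Section~\ref{sec:model} recalls the model. Section~\ref{sec:main} states the main theorem and presents the example. Section~\ref{sec:red} constructs the channels behind the theorem and bounds their performance. Section~\ref{sec:con} concludes. The longer proofs are in the appendices.

\emph{Notation}: Logarithms are to base $2$, $[1:n]=\{1,\dots,n\}$, and $t^+=\max\{t,0\}$. A binary vector is identified with its support. We write $\triangle$ for symmetric difference and $\bar K$ for the complement of a set $K$.

\section{System Model}\label{sec:model}
We use the model of~\cite{liu}, with finite alphabets. The source and the relay have inputs $X$ and $X_1$. The destination and the relay observe $Y$ and $Y_1$. The channel $P_{YY_1|XX_1S}$ is memoryless. The pairs $(S_i,S_{d,i})$, consisting of the channel state and the sensing parameter, are i.i.d.\ and independent of the message. A bounded function $d\ge0$ measures distortion.

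\begin{definition}
A $(2^{nR},n)$ code maps a uniform message $W\in[1:2^{nR}]$ to a codeword $X^n$, and lets the relay send $X_{1,i}=f_i(Y_1^{i-1})$. The destination computes $\hat W$ and $\hat S_d^n$ from $Y^n$. The pair $(R,D)$ is achievable if some sequence of codes has $\Pr(\hat W\ne W)\to0$ and
\[
\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\E\, d(S_{d,i},\hat S_{d,i})\le D.
\]
The least $D$ occurring in an achievable pair is $D_{\min}$. For $D\ge D_{\min}$, $C(D)$ is the supremum of the rates $R$ with $(R,D)$ achievable. The capacity $C$ is the same supremum without a distortion constraint.
\end{definition}

\begin{definition}
A channel is \emph{rational} if its probabilities and distortion values are rational. Its \emph{size} is $N=\max\{|\mathcal X|,|\mathcal X_1|,|\mathcal Y|,|\mathcal Y_1|\}$. A function $F$ on a class of rational channels is \emph{upper semicomputable} if some algorithm, given a channel in the class, lists rational numbers whose infimum is $F$.
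\end{definition}

An \emph{$\ell$-letter scheme} consists of a pmf for $X^\ell$, relay maps $f_1,\dots,f_\ell$, and an estimator of $S_d^\ell$ from $(X^\ell,Y^\ell)$. Its rate is $I(X^\ell;Y^\ell)/\ell$, and its distortion is the expected distortion per letter. The following fact is standard; compare~\cite{vdm,zhang}.

\begin{lemma}\label{lem:multi}
For $D>D_{\min}$, $C(D)$ is the supremum of the rates of all $\ell$-letter schemes, $\ell\ge1$, with distortion less than $D$.
\end{lemma}
\begin{IEEEproof}
Restart the relay every $\ell$ channel uses. This gives a memoryless channel from $X^\ell$ to $Y^\ell$, on which the conditional expected distortion is an input cost. Apply the coding theorem with input cost~\cite{egk}, and run the estimator on the decoded codeword. Decoding errors add vanishing distortion because $d$ is bounded.

Conversely, by Fano's inequality, codes achieving $(R,D)$ give schemes of rate at least $R-o(1)$ and distortion at most $D+o(1)$. Time sharing with an arbitrarily small proportion of a scheme of distortion below $D$ brings the distortion below $D$.
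\end{IEEEproof}

\section{Uncomputability of the Capacity-Distortion Function $C(D)$}\label{sec:main}
\subsection{Main Result}
By Lemma~\ref{lem:multi}, an algorithm can list lower bounds that converge to $C(D)$. The main theorem says that nothing comparable is possible from above.

\begin{theorem}\label{thm:main}
Let $g:\mathbb N\to\mathbb Q_{\ge0}$ be computable, with $g(N)=o(\log N)$.
\begin{enumerate}
\item[(a)] Consider the rational channels that have a uniform binary sensing parameter, Hamming distortion, and $D_{\min}<1/4$. No upper semicomputable function $F$ satisfies $|F-C(1/4)|\le g(N)$ on all of them.
\item[(b)] No upper semicomputable function $F$ satisfies $|F-C|\le g(N)$ on all rational relay channels.
\end{enumerate}
In particular, no algorithm computes $C(D)$ or $C$ to within $g(N)$ bits.
\end{theorem}
\begin{IEEEproof}
See Section~\ref{sec:bounds}.
\end{IEEEproof}

\begin{remark}
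Since $0\le C(D)\le C\le\log N$, the condition $g(N)=o(\log N)$ cannot be weakened to $g(N)=O(\log N)$.
\end{remark}

Call $F$ a \emph{finite-letter formula} if an algorithm, given the channel, expresses $F$ as an optimization problem of the following form.
\begin{itemize}
\item The variable is a pmf on a finite product alphabet.
\item The objective, to be maximized, is a minimum of finitely many rational linear combinations of joint entropies.
\item The constraints are finitely many non-strict rational linear inequalities in entropies and probabilities, and they are feasible.
\end{itemize}
This allows auxiliary random variables, Markov chains, distortion constraints, and $\ell$-letter extensions, as long as the alphabet sizes and $\ell$ can be computed from the channel. The upper bounds of~\cite[Theorem~1]{liu} and~\cite[Theorem~1]{egn} have this form. So does the lower bound of~\cite[Theorem~2]{liu}, with auxiliary alphabets of any computable size.

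\begin{corollary}\label{cor:formula}
For $g$ as in Theorem~\ref{thm:main}, no finite-letter formula is within $g(N)$ of $C(D)$, or of $C$, on all rational channels. The same holds for the infimum of an algorithmically generated sequence of such formulas.
\end{corollary}
\begin{IEEEproof}
The objective and the constraint functions have computable moduli of continuity. Given an integer $t$, choose a finite rational grid such that every pmf has a grid point at which each of these functions differs by at most $1/t$. Evaluate the functions on the grid to accuracy $1/t$. Keep the points at which every computed constraint is violated by at most $2/t$, and output the largest computed objective plus $2/t$.

Every output is at least $F$, and by compactness the outputs converge to $F$. Thus $F$ is upper semicomputable. So is the infimum of an algorithmically generated sequence of such functions, and Theorem~\ref{thm:main} applies.
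\end{IEEEproof}

\begin{remark}
Effectiveness is essential here. Li~\cite{li2} expresses capacity regions of general networks by first-order formulas whose random variables have no cardinality bounds. Such formulas do not give an algorithm, and they are consistent with Corollary~\ref{cor:formula}.
\end{remark}

\subsection{An Example}
The following channel is the basic component of our construction. Its good code is an uncoded relaying scheme, in the spirit of the linear relaying used for Gaussian channels in~\cite{emz}.

\begin{example}\label{ex:half}
The source input is $X=(Z,B)$, where $Z,B\in\{0,1\}^L$. The relay input is $X_1\in\{0,1\}^L\cup\{\bot\}$. The state is a uniform bit $K$, and $S_d=K$ with Hamming distortion. The relay observes $Z$ if $K=1$, and an erasure otherwise. The destination observes $Y=(Y',Y'')$. Here $Y'=Z$ if $K=0$, and $Y''=B$ if $X_1=B$; otherwise the respective output is an erasure.

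For every $D\ge0$ we have $L\le C(D)\le L+1$, whereas the lower bound of~\cite[Theorem~2]{liu} is at most $L/2+2$.
\end{example}
\begin{IEEEproof}
The destination always learns $K$, so sensing imposes no constraint. Let the $Z_i$ be independent and uniform, and set $B_{i+1}=Z_i$. At time $i+1$ the relay sends $Z_i$ if it received it, and $\bot$ otherwise. Each of $Z_1,\dots,Z_{n-1}$ reaches the destination, so $C(D)\ge L$. Given $X_1$, the pair $(Y,Y_1)$ is determined by $K$, $Z$, and whether $X_1=B$. The cut-set bound therefore gives $C(D)\le I(X;YY_1|X_1)\le L+1$.

Dropping a nonpositive term from the second rate constraint of~\cite[Theorem~2]{liu} shows that every rate given by that theorem satisfies
\[
R\le I(A;Y_1|UX_1)+I(XX_1;Y|UA)
\]
for some pmf $P_UP_{A|U}P_{X|UA}P_{X_1|U}$. The first term equals $\frac12I(A;Z|U)$. The second is at most $\frac12H(Z|UA)+H(Y''|UA)$. Given $(U,A)=(u,a)$, the variables $B$ and $X_1$ are independent, say with pmfs $(p_b)$ and $(q_b)$. Let $r$ be the resulting erasure probability of $Y''$. Then
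\[
H(Y''|u,a)=\sum_b q_bp_b\log\frac1{p_b}+\sum_b p_bq_b\log\frac1{q_b}+r\log\frac1r\le3\max_{0<t\le1}t\log\frac1t<2.
\]
Hence $R\le\frac12H(Z|U)+2\le L/2+2$.
\end{IEEEproof}

In this example the source may place $Z_i$ in any later position $B_j$, so a good code contains a permutation of the time indices. The next section uses several such permutations at once and makes the performance depend on how they compose.

\section{Relay Channels That Evaluate Subgroup Tests}\label{sec:red}
\subsection{Subgroup Tests}
A \emph{subgroup test} $\mathcal T$ consists of a finite set of generators of a free group, a finite set $\mathcal Q$ of elements of that group, and a function $\phi:2^{\mathcal Q}\to[0,1]\cap\mathbb Q$. For a left action $\sigma$ of the free group on a nonempty finite set $\Omega$, define
\[
\val(\sigma)=\frac1{|\Omega|}\sum_{x\in\Omega}\phi\big(\{u\in\mathcal Q:\sigma(u)x=x\}\big),
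\qquad \val(\mathcal T)=\sup_\sigma\val(\sigma).
\]
In~\cite{bclv}, a test is a distribution over finitely many $\{0,1\}$-valued challenges, and $\val(\mathcal T)$ is called its sofic value. Taking the union of the challenges' word sets and averaging their decisions gives the form above.

The identity $e$ fixes every point, and unused generators and words do not affect the value. We may therefore assume that $e\notin\mathcal Q$ and $k\triangleq|\mathcal Q|\ge2$.

\begin{theorem}[\cite{bclv,bcv}]\label{thm:bclv}
No algorithm, given a subgroup test $\mathcal T$ and a rational $\epsilon>0$, outputs a rational number within $\epsilon$ of $\val(\mathcal T)$.
\end{theorem}

\subsection{Construction of the Channel}
Fix a test $\mathcal T$, an even integer $L\ge2$, an integer $L'\ge0$, and a rational $v\in[0,1]$. We define a rational channel $\mathsf N(\mathcal T,L,L',v)$.

\subsubsection{Ports, Slots, and Fields}
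Let $r$ be the greatest length of a reduced word in $\mathcal Q$. Let $\mathcal P$ be the set of all reduced words of length at most $r$, and put $p=|\mathcal P|$. Its elements are called \emph{ports}. Let
\[
\mathcal R=\{(u,u')\in\mathcal P^2:uu'\in\mathcal P\}.
\]
The set of \emph{slots} is the disjoint union $\mathcal F=\mathcal P\sqcup\mathcal R$. With $m=|\mathcal F|$, give the slots the weights $4^m+2^t$, $t=0,\dots,m-1$, in any order. Write $c_f$ for the weight of slot $f$, and put $\Lambda=\sum_fc_f$.

\begin{lemma}\label{lem:weights}
If nonnegative integers $x_f$ satisfy $\sum_fx_fc_f=\Lambda$, then every $x_f$ equals $1$.
\end{lemma}
\begin{IEEEproof}
Index the slots by $t$ and put $s=\sum_tx_t$. Then $\sum_tx_t2^t=(m-s)4^m+2^m-1$. If $s>m$, the right side is negative. If $s<m$, the right side is at least $4^m$, while the left side is less than $m2^{m-1}<4^m$. So $s=m$, and $2^m-1$ is written as a sum of $m$ powers of two. If two of them were equal, repeated merging would give a binary expansion of $2^m-1$ with fewer than $m$ ones. Hence all $x_t=1$.
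\end{IEEEproof}

A \emph{field} has a port, a slot, and a \emph{gate}, which is a condition on a vector $J\in\{0,1\}^{\mathcal P}$. The set $\mathcal E$ of fields is as follows.
\begin{center}
\begin{tabular}{l|c|c|c}
Field & Port & Slot & Gate is open\\\hline
main field of $u\in\mathcal P$ & $u$ & $u$ & always\\
first field of $(u,u')\in\mathcal R$ & $u'$ & $(u,u')$ & if $J_{u'}\ne J_{uu'}$\\
second field of $(u,u')\in\mathcal R$ & $e$ & $(u,u')$ & if $J_e=J_u$
\end{tabular}
\end{center}
A field has the weight of its slot, and $c(\cdot)$ denotes the total weight of a set of fields. Thus $c(\mathcal E)\le2\Lambda$. Complementing all bits of $J$ leaves every gate unchanged.

Let $\Delta(J)$ be the set of fields whose gate is open and whose port $u$ has $J_u=1$. Define
\[
h(J)=\Lambda+|J|-\tfrac12c(\Delta(J))\in[0,\Lambda+p].
\]
For $T\subseteq\mathcal Q$, put $\chi_u=(-1)^{J_u+J_e}$ and $\nu=4k+2$, and define
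\begin{align}
\psi(T,J)&=\phi(T)-\sum_{u\in T}(1-\chi_u)-\sum_{u\in\mathcal Q\setminus T}\chi_u,\label{eq:psi}\\
q(T,J)&=\frac12+\frac{\psi(T,J)-v}{\nu}.\label{eq:q}
\end{align}
We call $\psi$ the \emph{score}. It lies in $[-2k,k+1]$, so $q\in[0,1]$.

\subsubsection{Inputs}
The source input is $X=(Z,B,M,M',T)$, with the following parts.
\begin{itemize}
\item The \emph{packet} $Z$ holds $c_fL$ bits for each slot $f$, and so $\Lambda L$ bits in total.
\item $B$ holds $c_fL$ bits for each field, where $f$ is the slot of that field. The strings in the fields of port $u$ together form the \emph{content} of that port.
\item $M$ and $M'$ are strings of $(\Lambda+p)L$ bits and $L'$ bits, respectively.
\item $T$ is a subset of $\mathcal Q$.
\end{itemize}
The relay input $X_1$ specifies, for every port, either a guess of its content or the symbol $\bot$. Set $J_u=1$ if the guess for port $u$ is correct, and $J_u=0$ otherwise.

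\subsubsection{Outputs}
The state $S=(K,S_d)$ consists of two independent uniform bits. The sensing parameter is $S_d$, and the distortion is Hamming distortion. The relay observes $K$, and it also observes $Z$ if $K=1$. The destination observes
\begin{itemize}
\item $K$ and $J$;
\item the packet $Z$, if $K=0$;
\item the strings in the fields of $\Delta(J)$, which are said to be \emph{delivered};
\item the first $h(J)L$ bits of $M$;
\item the pair $(S_d,M')$ with probability $q(T,J)$, and an erasure otherwise, using fresh randomness.
\end{itemize}

For a code or scheme of length $n$, let $\bar\psi$ and $\bar q$ be the time averages of $\E\psi(T_j,J_j)$ and $\E q(T_j,J_j)$. When $S_{d,j}$ is erased, it is independent of all inputs and outputs. The least distortion attainable by an estimator is therefore
\begin{equation}\label{eq:dist}
\frac{1-\bar q}2=\frac14-\frac{\bar\psi-v}{2\nu}.
\end{equation}

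\begin{remark}
The parts of the channel have the following roles. To reach the highest rate, the source must use fresh packets, and everything received by the relay must be delivered exactly once. We show that this forces each port to be tied to a single packet, which defines one permutation per port. The gates force these permutations to compose like the words that label them. The set $T$ is the source's claim about which words fix the current point. The score equals the value of the test in expectation when the claim is true, and it penalizes false claims.
\end{remark}

\subsection{Lower and Upper Bounds}\label{sec:bounds}
Put $\rho=\frac74\Lambda+\frac p2$.

\begin{proposition}\label{prop:lower}
For every finite action $\sigma$, there is a sequence of schemes for $\mathsf N(\mathcal T,L,L',v)$ along which $\bar\psi\to\val(\sigma)$ and the rate is at least $\rho L+L'\bar q-o(1)$.
\end{proposition}
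\begin{IEEEproof}
See Appendix~\ref{app:lower}.
\end{IEEEproof}

\begin{proposition}\label{prop:upper}
There is a positive integer $\Gamma$, computable from $\mathcal T$ alone, such that every code of every length $n$ for $\mathsf N(\mathcal T,L,L',v)$ satisfies
\begin{equation}\label{eq:upper}
\frac1nI(W;Y^n)\le\rho L+L'\bar q+\Gamma-\frac L\Gamma\big(\bar\psi-\val(\mathcal T)\big)^+.
\end{equation}
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:upper}.
\end{IEEEproof}

\begin{theorem}\label{thm:red}
Let $L$ be a positive multiple of $2\Gamma$.
\begin{enumerate}
\item[(a)] The channel $\mathsf N(\mathcal T,L,0,v)$ has $D_{\min}<1/4$ and $\rho L\le C\le\rho L+\Gamma$. Moreover,
\begin{align}
C(1/4)&\ge\rho L\quad\text{if }\val(\mathcal T)>v,\label{eq:yes}\\
C(1/4)&\le\rho L+\Gamma-\frac L\Gamma\big(v-\val(\mathcal T)\big).\label{eq:no}
\end{align}
\item[(b)] The capacity of $\mathsf N(\mathcal T,L,\nu L/\Gamma,0)$ satisfies
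\begin{equation}\label{eq:pure}
0\le C-\rho L-\frac L\Gamma\Big(\val(\mathcal T)+\frac\nu2\Big)\le\Gamma.
\end{equation}
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
(a) Take constant inputs with $T=\emptyset$, a correct guess at port $e$, and $\bot$ at all other ports. Then $\psi\ge k>v$, so $D_{\min}<1/4$ by~\eqref{eq:dist}. The bounds on $C$ follow from Lemma~\ref{lem:multi}, the two propositions, and Fano's inequality.

If $\val(\mathcal T)>v$, choose $\sigma$ with $\val(\sigma)>v$. The schemes of Proposition~\ref{prop:lower} eventually have distortion below $1/4$, which gives~\eqref{eq:yes}. By~\eqref{eq:dist}, codes achieving distortion $1/4$ have $\bar\psi\ge v-o(1)$. Then~\eqref{eq:upper} and Fano's inequality give~\eqref{eq:no}.

(b) Here $L'\bar q=\frac L\Gamma(\bar\psi+\frac\nu2)$. Substitute this into the two propositions, and use $\bar\psi-(\bar\psi-\val(\mathcal T))^+\le\val(\mathcal T)$ for the upper bound.
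\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Suppose that $F$ exists. We describe an algorithm that, given $\mathcal T$, lists rationals with infimum $\val(\mathcal T)$. Enumerating finite actions lists rationals with supremum $\val(\mathcal T)$. Running both lists until they come within $\epsilon$ of each other then contradicts Theorem~\ref{thm:bclv}.

For fixed $\mathcal T$, the channels in Theorem~\ref{thm:red} have $\log N=\Theta(L)$. Hence $g(N)=o(L)$.

For (a), first list the number $1$. Then run the algorithm for $F$ on the channels $\mathsf N(\mathcal T,L,0,v)$, interleaving the computations over all admissible $L$ and $v$. List $v$ whenever one of its computations outputs a number below $\rho L-g(N)$. In that event $C(1/4)<\rho L$, so $\val(\mathcal T)\le v$ by~\eqref{eq:yes}. Conversely, if $v>\val(\mathcal T)$, then~\eqref{eq:no} gives $F\le C(1/4)+g(N)<\rho L-g(N)$ for large $L$, so $v$ is listed.

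For (b), run the algorithm for $F$ on the channels of Theorem~\ref{thm:red}(b), interleaving over $L$. For each output $y$, list
\[
\frac\Gamma L\big(y+g(N)-\rho L\big)-\frac\nu2.
\]
By~\eqref{eq:pure}, every listed number is at least $\val(\mathcal T)$. For a given $L$, their infimum is at most $\val(\mathcal T)+\Gamma(\Gamma+2g(N))/L$, which tends to $\val(\mathcal T)$.
\end{IEEEproof}

\begin{remark}
For the channels in Theorem~\ref{thm:red}(a), the capacity is known to within $\Gamma$, which does not grow with $L$. What cannot be computed is the rate lost to the sensing constraint. By contrast, $D_{\min}$ has a single-letter expression for every channel~\cite[Theorem~3]{liu}.
\end{remark}

\section{Conclusion}\label{sec:con}
The capacity-distortion function of the general memoryless relay channel has no computable characterization, and neither does its capacity. Both statements persist when an error of $o(\log N)$ bits is allowed. Exact finite-letter results must therefore be confined to restricted classes of channels, such as those in~\cite{ceg,liu}.

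Our channels have alphabets of unbounded size. We do not show that a single rational channel has a noncomputable capacity, or that uncomputability holds for some fixed alphabet size. The construction also relies on the interaction of $X$ and $X_1$ at the destination, so it does not cover relay channels with orthogonal receiver components. These questions remain open.

\appendices
\section{Proof of Proposition~\ref{prop:lower}}\label{app:lower}
Let $\sigma$ act on $\Omega$. We use blocks $b=0,1,\dots,b_0$ of $|\Omega|$ channel uses each, and index time by pairs $(b,x)$ with $x\in\Omega$.

\subsubsection{Encoding}
All packets and all strings $M,M'$ are independent and uniform. In block $0$, the inputs $B$ and $T$ are fixed arbitrarily, and the relay sends $\bot$ at every port.

At time $(b,x)$ with $b\ge1$, a field with port $u$ and slot $f$ holds slot $f$ of the packet $Z_{b-1,\sigma(u)x}$. The source declares $T=\{u\in\mathcal Q:\sigma(u)x=x\}$. The relay sends the content of port $u$ if it received that packet, and $\bot$ otherwise. Thus $J_u=K_{b-1,\sigma(u)x}$.

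\subsubsection{Recovery of the Packets}
Consider $Z_{b-1,y}$, and abbreviate $K_{b-1,x}$ to $K_x$. If $K_y=0$, the destination receives the packet directly, and no field holding a part of it is delivered.

Suppose that $K_y=1$. Slot $u\in\mathcal P$ is delivered by a main field at time $(b,\sigma(u)^{-1}y)$. Slot $(u,u')\in\mathcal R$ is held by two fields. The first is at time $(b,\sigma(u')^{-1}y)$, and it is delivered if and only if $K_y\ne K_{\sigma(u)y}$. The second is at time $(b,y)$, and it is delivered if and only if $K_y=K_{\sigma(u)y}$. Hence every slot is delivered exactly once.

\subsubsection{Rate and Score}
In each block $b\ge1$, the expected delivered weight is $\Lambda/2$ per channel use, and $\E|J|=p/2$. So the average of $\E h(J)$ over the block is $\frac34\Lambda+\frac p2$.

The variables $K$, $J$, and the erasure indicators are independent of the uniform data bits. The mutual information is therefore at least the expected number of data bits recovered. As $b_0\to\infty$, this number per channel use is at least
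\[
\Lambda L+\Big(\frac34\Lambda+\frac p2\Big)L+L'\bar q-o(1)=\rho L+L'\bar q-o(1).
\]
Finally, for $b\ge1$, $\E\chi_u$ equals $1$ if $\sigma(u)x=x$ and $0$ otherwise. By~\eqref{eq:psi}, the expected score at time $(b,x)$ is $\phi(T)$. Hence $\bar\psi\to\val(\sigma)$.

\section{Proof of Proposition~\ref{prop:upper}}\label{app:upper}
Fix a code of length $n$. Every constant hidden in $O(\cdot)$ below depends only on $\mathcal T$, and can be computed from $\mathcal T$ by following the proof. In particular, none depends on $L$, $L'$, $v$, $n$, or the code.

From now on, a port is a pair $a=(j,u)\in[1:n]\times\mathcal P$, and a field is an element of $[1:n]\times\mathcal E$. We regard $K=\{i:K_i=1\}$ as a uniform subset of $[1:n]$. It is independent of $W$.

For $\kappa\subseteq[1:n]$, let $J(\kappa)$ be the set of ports that the relay would guess correctly if $K$ were $\kappa$. Let $\mathcal D(\kappa)$ be the set of fields that would then be delivered. Both sets are functions of $(W,\kappa)$. Write
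\[
J=J(K),\quad J'=J(\bar K),\quad\mathcal D=\mathcal D(K),\quad\mathcal D'=\mathcal D(\bar K),\quad\mathcal A=\mathcal D\cup\mathcal D'.
\]
For a random set $\mathcal I$ of times, $Z_{\mathcal I}$ denotes $\mathcal I$ together with the packets at those times. For a random set of fields, $B_{\mathcal I}$ is defined in the same way. We use two facts repeatedly.
\begin{itemize}
\item[(F1)] Any random set of times, ports, or fields has entropy $O(n)$. Consequently,
\[
H(Z_{\mathcal I})\le\Lambda L\,\E|\mathcal I|+n,\qquad H(B_{\mathcal I})\le L\,\E c(\mathcal I)+O(n).
\]
\item[(F2)] The contents of the ports in $J(\kappa)$ are determined by $(Z_\kappa,J(\kappa))$. Indeed, they equal the relay's guesses, which are computed from $Z_\kappa$.
\end{itemize}

We first define a quantity $\epsilon$ that measures how far the code is from the highest rate. We then show that $\bar\psi\le\val(\mathcal T)+O(\epsilon)$.

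\subsection{The Rate Deficit}
Define
\begin{align*}
\theta&=\frac{H(Z_{\bar K},B_{\mathcal D})}{nL},&\delta&=\frac{\E c(\mathcal D)}n,&\omega&=\frac{\E|J\cap J'|}n,\\
\alpha&=\Lambda-\theta,&\beta&=\frac\Lambda2+\delta-\theta,&\zeta&=p-\frac{\E|J\cup J'|}n,
\end{align*}
and put
\[
\epsilon=|\alpha|+|\beta|+\zeta+\frac1L.
\]
By (F2), the pair $(Z_{\bar K},B_{\mathcal D})$ is a function of $(Z^n,K,J)$, so $\alpha\ge-O(1/L)$. By (F1), $\beta\ge-O(1/L)$.

We have $H(B_{\mathcal D}|Z_{\bar K})\ge nL(\theta-\Lambda/2)-n$. The pairs $(W,K)$ and $(W,\bar K)$ have the same law, so $H(B_{\mathcal D'})=H(B_{\mathcal D})$ obeys the same lower bound. By (F2), $B_{\mathcal D'}$ is a function of $(Z_{\bar K},J')$. Therefore
\begin{align}
H(B_{\mathcal A})&\ge H(B_{\mathcal D'},B_{\mathcal D})-O(n)\notag\\
&\ge H(B_{\mathcal D'})+H(B_{\mathcal D}|Z_{\bar K},J')-O(n)\notag\\
&\ge nL(\Lambda-2\alpha)-O(n).\label{eq:HA}
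\end{align}
By (F1), this gives $\E c(\mathcal A)\ge n(\Lambda-2\alpha)-O(n/L)$. On the other hand,
\[
\E c(\mathcal A)+\E c(\mathcal D\cap\mathcal D')=2n\delta=n(\Lambda-2\alpha+2\beta).
\]
It follows that $\E c(\mathcal D\cap\mathcal D')\le2\beta n+O(n/L)$ and that
\begin{equation}\label{eq:tight}
|\E c(\mathcal A)-n\Lambda|=O(\epsilon n),\qquad L\,\E c(\mathcal A)-H(B_{\mathcal A})\le O(\epsilon nL).
\end{equation}
Each port in $J\cap J'$ contributes its main field, of weight at least $4$, to $\mathcal D\cap\mathcal D'$. Hence
\begin{equation}\label{eq:omega}
\omega\le\beta/2+O(1/L).
\end{equation}

By symmetry, $\E|J|=n(p+\omega-\zeta)/2$. We bound $I(W;Y^n)$ by $H(Y^n)$, and charge $p+2$ bits per channel use for $J$, the erasure indicator, and $S_d$. This gives
\begin{align}
\frac1nI(W;Y^n)-L'\bar q
&\le L\Big(\theta+\Lambda+\frac{p+\omega-\zeta}2-\frac\delta2\Big)+O(1)\notag\\
&=L\Big(\rho-\frac{\alpha+\beta+\zeta-\omega}2\Big)+O(1)\notag\\
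&\le\rho L-\frac{\epsilon L}4+O(1).\label{eq:deficit}
\end{align}
The last step uses~\eqref{eq:omega} and $\alpha,\beta\ge-O(1/L)$.

\subsection{An Inequality for Several Erasure Patterns}
For a port $a$, let $\lambda_a$ be the total weight of its fields that lie in $\mathcal A$. This is a function of $(W,K)$. We have $0\le\lambda_a\le2\Lambda$ and $\sum_a\lambda_a=c(\mathcal A)$. Also, $\lambda_a\ge1$ whenever $a\in J\cup J'$.

\begin{lemma}\label{lem:union}
Let $K^1,K^2,K^3$ be random subsets of $[1:n]$, jointly distributed with $(W,K)$ in any way. Put $G=J(K^1)\cup J(K^2)\cup J(K^3)$. Then
\[
\E\sum_{a\in G}\lambda_a\le\Lambda\,\E|K^1\cup K^2\cup K^3|+O(\epsilon n).
\]
\end{lemma}
\begin{IEEEproof}
By (F2), $B_{\mathcal A}$ is determined by the following data: the sets $\mathcal A$, $K^t$, and $J(K^t)$ for $t=1,2,3$; the packets at the times in $K^1\cup K^2\cup K^3$; and the strings in those fields of $\mathcal A$ whose ports lie outside $G$. By (F1),
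\[
H(B_{\mathcal A})\le L\Big(\Lambda\,\E|K^1\cup K^2\cup K^3|+\E c(\mathcal A)-\E\sum_{a\in G}\lambda_a\Big)+O(n).
\]
Now apply the second part of~\eqref{eq:tight}.
\end{IEEEproof}

\subsection{Each Port Follows One Packet}
Encode $\kappa\subseteq[1:n]$ by $x\in\{\pm1\}^n$, with $x_i=-1$ if and only if $i\in\kappa$. Fix a value of $W$ and a port $a$. Let $F_a(x)=-1$ if $a\in J(\kappa)$, and $F_a(x)=1$ otherwise. Write its Fourier expansion as
\[
F_a(x)=\sum_{I\subseteq[1:n]}\hat F_a(I)\prod_{i\in I}x_i.
\]
Let $\pi(a)$ be the least index $i$ that maximizes $\hat F_a(\{i\})$. Put
\[
\mu_a=\hat F_a(\emptyset),\qquad\eta_a=\frac{1-\hat F_a(\{\pi(a)\})}2\in[0,1].
\]
All three are functions of $W$. For uniform $\kappa$, the number $\eta_a$ is the probability that exactly one of the events $a\in J(\kappa)$ and $\pi(a)\in\kappa$ occurs. We claim that
\begin{equation}\label{eq:eta}
\E\sum_a\eta_a=O(\epsilon n).
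\end{equation}

First, $\mu_a$ is the mean of $(F_a(x)+F_a(-x))/2$. So $|\mu_a|$ is at most the conditional probability, given $W$, that $a$ lies in both or neither of $J$ and $J'$. By~\eqref{eq:omega},
\begin{equation}\label{eq:mu}
\E\sum_a|\mu_a|\le n(\omega+\zeta)=O(\epsilon n).
\end{equation}

Next, we use the query distribution of H{\aa}stad's test~\cite{hastad}. Let $x,y,\xi\in\{\pm1\}^n$ be independent of each other and of $(W,K)$. The vectors $x$ and $y$ are uniform, and the $\xi_i$ are i.i.d.\ with mean $1/2$. Put $z_i=x_iy_i\xi_i$, and let $K^1,K^2,K^3$ be the sets encoded by $x,y,z$. An index lies in none of these sets with probability $\frac14\cdot\frac34$, so
\[
\E|K^1\cup K^2\cup K^3|=\frac{13}{16}n.
\]
The vectors $x,y,z$ are uniform and pairwise independent. Expanding the product of $(1+F_a(\cdot))/2$ over the three vectors gives
\[
\Pr(a\notin G\,|\,W)=\frac18\Big(1+3\mu_a+3\mu_a^2+\mu_a^3+\sum_{I\ne\emptyset}2^{-|I|}\hat F_a(I)^3\Big).
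\]
The coefficient $2^{-|I|}\hat F_a(I)$ is at most $\frac12-\eta_a$ if $|I|=1$, and at most $\frac14$ if $|I|\ge2$. By Parseval's identity, the last sum is at most $\max\{\frac12-\eta_a,\frac14\}\le\frac12-\frac{\eta_a}4$. Hence
\[
\Pr(a\in G\,|\,W)\ge\frac{13}{16}-|\mu_a|+\frac{\eta_a}{32}.
\]
Given $W$, the set $G$ is independent of the $\lambda_a$. Lemma~\ref{lem:union} therefore yields
\[
\frac{13}{16}\E c(\mathcal A)-2\Lambda\,\E\sum_a|\mu_a|+\frac1{32}\E\sum_a\lambda_a\eta_a\le\frac{13}{16}n\Lambda+O(\epsilon n).
\]
By~\eqref{eq:tight} and~\eqref{eq:mu}, $\E\sum_a\lambda_a\eta_a=O(\epsilon n)$. We have $\lambda_a\ge1$ except at the ports outside $J\cup J'$, whose expected number is $\zeta n$. This proves~\eqref{eq:eta}.

\subsection{Each Packet Carries the Same Load}
Define the load of index $i$ by $\ell_i=\sum_{a:\pi(a)=i}\lambda_a$, and let $\mathcal V=\{i:\ell_i>\Lambda\}$. Let $K^1$ be uniform and independent of $(W,K)$, and put $K^2=K^3=K^1\triangle\mathcal V$. Given $(W,K)$, each of these sets is uniform, and their union is $K^1\cup\mathcal V$.

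Given $(W,K)$, the probability that $\pi(a)\in K^1\cup\mathcal V$ but $a\notin G$ is thus at most $2\eta_a$. Lemma~\ref{lem:union} and~\eqref{eq:eta} give
\[
\E\sum_{i\in K^1\cup\mathcal V}(\ell_i-\Lambda)\le O(\epsilon n).
\]
Averaging over $K^1$ shows that the left side equals
\[
\frac12\E\sum_i(\ell_i-\Lambda)+\frac12\E\sum_i(\ell_i-\Lambda)^+.
\]
Since $\sum_i\ell_i=c(\mathcal A)$, the first term has absolute value $O(\epsilon n)$ by~\eqref{eq:tight}. So the second term is $O(\epsilon n)$ too, and
\begin{equation}\label{eq:load}
\E\sum_i|\ell_i-\Lambda|=O(\epsilon n).
\end{equation}

Write $\pi_u(j)=\pi((j,u))$, and define $\tilde J_j\in\{0,1\}^{\mathcal P}$ by $\tilde J_{j,u}=K_{\pi_u(j)}$. Call time $j$ \emph{faithful} if $J_{j,u}=\tilde J_{j,u}$ and $J'_{j,u}=1-\tilde J_{j,u}$ for every $u$. The expected number of unfaithful times is at most $2\,\E\sum_a\eta_a=O(\epsilon n)$.

At a faithful time $j$, every port lies in exactly one of $J$ and $J'$. Gates are invariant under complementation. Hence the fields of $\mathcal A$ at time $j$ are exactly those whose gates are open under $\tilde J_j$.

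Let $\tilde\ell_i$ be the total weight of the fields, over all times $j$, whose gate is open under $\tilde J_j$ and whose port $u$ has $\pi_u(j)=i$. Each unfaithful time contributes at most $2\Lambda$ to $\sum_i|\tilde\ell_i-\ell_i|$. The loads are integers, so~\eqref{eq:load} implies
\begin{equation}\label{eq:ideal}
\E\,|\{i:\tilde\ell_i\ne\Lambda\}|=O(\epsilon n).
\end{equation}

\subsection{Extraction of a Group Action}
Fix a value of $W$. Call an index $i$ \emph{regular} if both of the following hold.
\begin{enumerate}
\item[(i)] For each $u\in\mathcal P$, there is exactly one time $j$ with $\pi_u(j)=i$. Denote it by $j_u(i)$.
\item[(ii)] For each $(u,u')\in\mathcal R$, we have $\pi_{uu'}(j_{u'}(i))=\pi_u(j_e(i))$.
\end{enumerate}

Write $\tilde\ell_i=\sum_fx_fc_f$, where $x_f$ counts the fields with slot $f$ that contribute to $\tilde\ell_i$. By Lemma~\ref{lem:weights}, $\tilde\ell_i=\Lambda$ forces every $x_f$ to equal $1$.

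For $u\in\mathcal P$ we have $x_u=|\pi_u^{-1}(i)|$. So if (i) fails, then $\tilde\ell_i\ne\Lambda$ for every $K$. Suppose instead that (i) holds and that (ii) fails for $(u,u')$. Then $i'=\pi_{uu'}(j_{u'}(i))$ and $i''=\pi_u(j_e(i))$ are distinct, and
\[
x_{(u,u')}=\mathbf 1\{K_i\ne K_{i'}\}+\mathbf 1\{K_i=K_{i''}\}.
\]
This equals $1$ only if $K_{i'}=K_{i''}$, an event of probability $1/2$.

Thus every irregular index has $\Pr(\tilde\ell_i\ne\Lambda\,|\,W)\ge1/2$. Let $\iota=\iota(W)$ be the number of irregular indices. By~\eqref{eq:ideal},
\begin{equation}\label{eq:iota}
\E\,\iota=O(\epsilon n).
\end{equation}

By (i), $\pi_u$ maps the preimage of the regular indices bijectively onto the regular indices. Extend this bijection to a permutation $\bar\pi_u$ of $[1:n]$. It differs from $\pi_u$ at no more than $\iota$ points. Put $\tau_u=\bar\pi_u\bar\pi_e^{-1}$.

Let $\dist$ denote the number of points at which two permutations differ. This metric is invariant under left and right multiplication. For $(u,u')\in\mathcal R$, condition (ii) gives
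\begin{equation}\label{eq:hom}
\dist(\tau_{uu'},\tau_u\tau_{u'})=\dist(\bar\pi_{uu'}\bar\pi_{u'}^{-1},\bar\pi_u\bar\pi_e^{-1})\le3\iota.
\end{equation}
Here $\iota$ accounts for the irregular indices, and $2\iota$ for replacing $\pi_{uu'}$ and $\pi_u$ by $\bar\pi_{uu'}$ and $\bar\pi_u$.

Define an action $\sigma$ of the free group on $[1:n]$ by $\sigma(s)=\tau_s$ for each generator $s$. Since $\tau_e$ is the identity,~\eqref{eq:hom} applied to $(s^{-1},s)$ gives $\dist(\tau_{s^{-1}},\sigma(s^{-1}))\le3\iota$. Removing one letter at a time and applying~\eqref{eq:hom}, we obtain
\[
\dist(\tau_u,\sigma(u))\le6r\iota\qquad\text{for all }u\in\mathcal P.
\]
Hence, for all but $O(\iota)$ times $j$, we have $\pi_u(j)=\sigma(u)\bar\pi_e(j)$ simultaneously for all $u\in\mathcal P$. At such a time, the set
\[
T_j^*=\{u\in\mathcal Q:\pi_u(j)=\pi_e(j)\}
\]
consists exactly of the words in $\mathcal Q$ that fix $\bar\pi_e(j)$ under $\sigma$. Since $\bar\pi_e$ is a permutation and $0\le\phi\le1$,
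\begin{equation}\label{eq:val}
\sum_j\phi(T_j^*)\le n\val(\sigma)+O(\iota)\le n\val(\mathcal T)+O(\iota).
\end{equation}

\subsection{The Score}
The sets $T_j$ and $T_j^*$ and the maps $\pi_u$ are functions of $W$, while $K$ is uniform and independent of $W$. Given $W$, the mean of $(-1)^{\tilde J_{j,u}+\tilde J_{j,e}}$ is therefore $\mathbf 1\{u\in T_j^*\}$ for each $u\in\mathcal Q$. By~\eqref{eq:psi} and $0\le\phi\le1$,
\[
\E[\psi(T_j,\tilde J_j)\,|\,W]=\phi(T_j)-|T_j\triangle T_j^*|\le\phi(T_j^*).
\]
The score is bounded, and $J_j=\tilde J_j$ at every faithful time. Together with~\eqref{eq:iota} and~\eqref{eq:val}, this gives
\[
\bar\psi\le\val(\mathcal T)+\Gamma_1\epsilon
\]
for a positive constant $\Gamma_1$ computable from $\mathcal T$.

Let $\Gamma_2$ be the constant in the last line of~\eqref{eq:deficit}, and choose an integer $\Gamma\ge\max\{4\Gamma_1,\Gamma_2\}$. Then $\epsilon/4\ge(\bar\psi-\val(\mathcal T))^+/\Gamma$. Substituting this into~\eqref{eq:deficit} proves~\eqref{eq:upper}.

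\end{document}
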